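\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Bad}{\mathbf{Bad}}
\newcommand{\DD}{\mathbf{D}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\vre}{\varepsilon}
\newcommand{\sm}{\smallsetminus}
\newcommand{\dz}[1]{\langle #1\rangle}

\begin{document}
\title[Topological dimension of badly approximable matrices]
{The topological dimension of the set of badly approximable matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By a theorem of Schmidt, the badly approximable $n\times n$ matrices
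form a set of Hausdorff dimension $n^2$. We prove that the topological
dimension of this set is $n(n-1)/2$. For $m\times n$ matrices we give an
upper bound, which is attained when one of $m,n$ divides the other.
\end{abstract}

\section{Introduction}

Let $m,n$ be positive integers and let $M_{m,n}$ be the space of real
$m\times n$ matrices. Write $|\cdot|$ for the supremum norm of a vector or
a matrix, and $\dz{y}$ for the distance from $y\in\R^m$ to $\Z^m$. For
$\tau\geq n/m$ put
\[
\DD_\tau(m,n)=\Big\{X\in M_{m,n}:
\inf_{q\in\Z^n\sm\{0\}}|q|^{\tau}\dz{Xq}>0\Big\}.
\]
The elements of $\Bad(m,n)=\DD_{n/m}(m,n)$ are called \emph{badly
approximable}. Schmidt \cite{Schmidt} proved that this null set has
Hausdorff dimension $mn$, and its metric size is by now understood in
detail; see for example \cite{BK, Wu}. Here we ask for its
\emph{topological} (covering) dimension, which is what $\dim$ will denote.
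No row or column of a badly approximable matrix is rational, and this gives
$\dim\Bad(m,n)\leq mn-\max(m,n)$. The question is thus answered when
$\min(m,n)=1$, but as far as we know it has been open in every other case,
including $m=n=2$.

Write $\ell=\gcd(m,n)$, $m=\ell m'$, $n=\ell n'$, and set
\begin{align*}
k^+(m,n)&=\tfrac12\,(mn-m-n+\ell),\\
k^-(m,n)&=k^+(m,n)-\tfrac{\ell}{2}\big(\min(m',n')-1\big)\big(\max(m',n')-3\big).
\end{align*}
Our main result is the following.

\begin{theorem}\label{thm: main}
For every $n$,
\[
\dim\Bad(n,n)=\frac{n(n-1)}{2}.
\]
More generally, $k^-(m,n)\leq\dim\Bad(m,n)\leq k^+(m,n)$ for all $m,n$.
In particular the dimension equals $k^+(m,n)$ if one of $m,n$ divides the
other, or if they are in the ratio $2:3$.
\end{theorem}

When one of $m,n$ divides the other, the lower bound comes from block
triangular matrices and is elementary. The main point is the upper bound,
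which we deduce from a general result (Theorem \ref{thm: staircase}) on
rational points of compact sets of matrices. That result has two further
consequences. Recall that $X$ is \emph{singular} if for every $\vre>0$ and
all large $Q$ there is $q\in\Z^n$ with $0<|q|\leq Q$ and
$\dz{Xq}\leq\vre Q^{-n/m}$.

\begin{theorem}\label{thm: singular}
A $\sigma$-compact subset of $M_{m,n}$ of dimension greater than
$k^+(m,n)$ contains a singular matrix.
\end{theorem}

\begin{theorem}\label{thm: type}
For all $m,n$ and all $\tau\geq n/m$,
\[
\dim\DD_\tau(m,n)\leq\sum_{i=0}^{m-1}\min\big(n,\lfloor\tau i\rfloor\big),
\]
with equality if $\tau$ or $1/\tau$ is an integer.
\end{theorem}

Theorem \ref{thm: main} also has a dynamical form. Let $d=m+n$ and let
$g_t=\mathrm{diag}(e^{t/m}I_m,e^{-t/n}I_n)$ act on the space of lattices
$\mathcal{L}_d=\SL_d(\R)/\SL_d(\Z)$. The bounded orbits of this flow fill a
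set of full Hausdorff dimension \cite{KM}. Topologically they fill much
less.

\begin{corollary}\label{cor: flow}
The union of the bounded orbits $\{g_tx:t\in\R\}$ in $\mathcal{L}_d$ has
dimension at most $m^2+n^2-1+2k^+(m,n)$, and there is a compact invariant
set of dimension at least $m^2+n^2-1+2k^-(m,n)$. In particular, for $m=n$
the least codimension of a compact invariant set is $n^2+n$.
\end{corollary}

For a hyperbolic toral automorphism the corresponding question goes back to
Hirsch and Williams \cite{Hirsch}, who excluded compact invariant sets of
codimension one. Hancock \cite{Hancock} and Przytycki \cite{Przytycki}
constructed invariant sets of the smaller dimensions by repeatedly
perturbing a disc. In \S\ref{sec: cubes} we adapt their idea to the space of
lattices, to get the lower bound when neither of $m,n$ divides the other.
Covering dimension was used in the study of lattices by McMullen
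\cite{McMullen}, for a different purpose.

We do not determine $\dim\Bad(m,n)$ when $k^-<k^+$. The smallest such cases
are $2\times5$ matrices, where the dimension is $1$ or $2$, and $3\times4$
matrices, where it is $2$ or $3$.

\section{Preliminaries}

\subsection{Facts from dimension theory}
All spaces are separable and metrizable, and \cite{Engelking} is our
reference. We use freely that dimension is monotone, local and subadditive
for products. We also use the \emph{sum theorem}: the dimension of a
countable union of closed sets is the supremum of their dimensions. The
following refinement of Hurewicz's theorem on dimension-lowering maps is due
to Va\u{\i}n\v{s}te\u{\i}n; see \cite[\S4.3]{Engelking}.

\begin{proposition}\label{prop: vainstein}
Let $f:K\to B$ be a continuous surjection of nonempty finite-dimensional
compact metric spaces, and let $B_e=\{y\in B:\dim f^{-1}(y)\geq e\}$. Then
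for some $e\geq0$ the set $B_e$ is nonempty and $\dim K\leq\dim B_e+e$.
\end{proposition}

The next two lemmas are classical as well. The first is due to N\"obeling.

\begin{lemma}\label{lem: nobeling}
Let $v_1,\dots,v_m$ be a basis of $\R^m$ and let $F\subset\R^m$ be compact
with $\dim F\geq e\geq1$. Then there is $S\subset\{1,\dots,m\}$ with $e$
elements such that the image of $F$ under $x\mapsto(v_i\cdot x)_{i\in S}$
has nonempty interior in $\R^e$.
\end{lemma}

\begin{proof}
We may take the $v_i$ to be the standard basis. Suppose that all these images
are nowhere dense. By Baire's theorem there is $t\in\R^m$ such that, for
every $S$, the image of $F-t$ misses $\Q^e$. Then every point of $F-t$ has
fewer than $e$ rational coordinates. The set of such points has dimension at
most $e-1$ (see \cite[\S1.5]{Engelking}), a contradiction.
\end{proof}

Call a continuous map from $[0,1]^k$ to a metric space \emph{separating} if
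none of its fibers meets two opposite faces of the cube. A product of
separating maps is separating.

\begin{lemma}\label{lem: lebesgue}
The image of a separating map on $[0,1]^k$ has dimension at least $k$.
\end{lemma}

\begin{proof}
Opposite faces have disjoint compact images. If the image had dimension less
than $k$, it would have a finite open cover of multiplicity at most $k$ with
no member meeting the images of two opposite faces. The preimage of this
cover would violate Lebesgue's covering theorem.
\end{proof}

\subsection{Rational blocks}
For $J\subset\{1,\dots,n\}$ let $X_J$ be the submatrix of $X$ formed by the
columns in $J$. The following obstruction to being badly approximable is an
instance of the constraining pencils of \cite{ABRS}.

\begin{lemma}\label{lem: block}
Let $P$ be an integer $a\times m$ matrix of rank $a\geq1$, and let $J$ have
$b$ elements. Suppose that $PX_J$ is rational and that $b>\tau(m-a)$, where
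$\tau\geq n/m$. Then $X\notin\DD_\tau(m,n)$, and $X$ is singular.
\end{lemma}

\begin{proof}
As $P\Z^m$ has finite index in $\Z^a$, there is an integer $N\geq1$ with
$NPX_J\Z^b\subset P\Z^m$. Hence if $q\in N\Z^n$ is supported in $J$, then
$Xq$ modulo $\Z^m$ lies in the torus $(\ker P+\Z^m)/\Z^m$, which has
dimension $m-a$. If $a=m$ then $\dz{Xq}=0$ for all these $q$, and we are
done. Otherwise, for $Q\geq1$ at least $Q^b$ of these $q$ have all
coordinates in $[0,NQ]$. By the pigeonhole principle, the difference $q$ of
two of them satisfies
\[
0<|q|\leq NQ,\qquad \dz{Xq}\leq CQ^{-b/(m-a)},
\]
with $C$ independent of $Q$. Both assertions follow from
$b/(m-a)>\tau\geq n/m$.
\end{proof}

\subsection{Triangular matrices and trajectories}

\begin{lemma}\label{lem: triangular}
Let $X=(X_{ij})_{1\leq i,j\leq s}$ be a block matrix with $X_{ij}=0$ for
$i>j$. Suppose that each $X_{ii}$ satisfies $|q|^\tau\dz{X_{ii}q}\geq c$ for
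all nonzero integer vectors $q$. Then so does $X$, and so does any matrix
obtained from $X$ by adding rows.
\end{lemma}

\begin{proof}
Write $q=(q_1,\dots,q_s)$ and let $q_i$ be the last nonzero block. The
$i$-th block of $Xq$ is $X_{ii}q_i$, so
$\dz{Xq}\geq c|q_i|^{-\tau}\geq c|q|^{-\tau}$. Adding rows cannot decrease
$\dz{Xq}$.
\end{proof}

A subset of $M_{m,n}$ is \emph{uniformly badly approximable} if
$|q|^{n/m}\dz{Xq}$ has a positive lower bound over all $X$ in the set and
all $q\in\Z^n\sm\{0\}$. Put
\[
u_X=\begin{pmatrix}I_m&X\\0&I_n\end{pmatrix},\qquad
\kappa=\frac1m+\frac1n,
\]
so that $g_tu_Xg_{-t}=u_{e^{\kappa t}X}$. By Dani's correspondence
\cite{Dani}, a set is uniformly badly approximable if and only if the
lattices $g_tu_X\Z^d$, with $t\geq0$ and $X$ in the set, lie in a compact
subset of $\mathcal{L}_d$. Equivalently, the lengths of their nonzero
vectors have a positive lower bound.

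\section{Reduction to two topological statements}\label{sec: reduction}

The first statement says that, after a rational change of basis on the left,
a set of dimension $k$ contains a matrix with $k$ rational entries, all
pushed to the top of their columns.

\begin{theorem}\label{thm: staircase}
Let $K\subset M_{m,n}$ be nonempty and $\sigma$-compact. Then there are
linearly independent $p_1,\dots,p_m\in\Z^m$, integers
$e_1,\dots,e_n\in\{0,\dots,m\}$ with $e_1+\dots+e_n\geq\dim K$, and a matrix
in $K$ whose columns $x_1,\dots,x_n$ satisfy
\[
p_i\cdot x_j\in\Q\quad\text{whenever } i\leq e_j.
\]
\end{theorem}

Lemma \ref{lem: nobeling} alone gives the right number of rational entries,
but with no control on their position. The position is what produces large
rational blocks. The second statement is needed only for the lower bound.

\begin{theorem}\label{thm: cubes}
Suppose that $\gcd(m,n)=1$. Let $P$ be a compact polyhedron of dimension less
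than $\min(m,n)$, let $f_0:P\to M_{m,n}$ be continuous, and let $\eta>0$.
Then there is a continuous $f:P\to M_{m,n}$ such that $|f-f_0|\leq\eta$ and
$f(P)$ is uniformly badly approximable.
\end{theorem}

These theorems are proved in \S\ref{sec: staircase} and \S\ref{sec: cubes}.
Assuming them, we now derive the results of the introduction.

\begin{proof}[Proof of Theorems \ref{thm: singular} and \ref{thm: type}]
Let $K$ be $\sigma$-compact with
\begin{equation}\label{eq: big}
\dim K>\sum_{a=1}^{m}\min\big(n,\lfloor\tau(m-a)\rfloor\big).
\end{equation}
Take $p_i$, $e_j$ and $X\in K$ from Theorem \ref{thm: staircase}. For
$1\leq a\leq m$ let $J_a=\{j:e_j\geq a\}$, and let $P_a$ be the matrix with
rows $p_1,\dots,p_a$. Then $P_aX_{J_a}$ is rational, and
\[
\sum_a\#J_a=\sum_je_j\geq\dim K .
\]
Since $\#J_a\leq n$, \eqref{eq: big} shows that $\#J_a>\tau(m-a)$ for some
$a$. By Lemma \ref{lem: block}, $X$ is singular and $X\notin\DD_\tau(m,n)$.
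The set $\DD_\tau(m,n)$ is $\sigma$-compact, so this proves the inequality in
Theorem \ref{thm: type}.

For $1\leq i\leq m-1$, the sum $\lfloor ni/m\rfloor+\lfloor n(m-i)/m\rfloor$
is $n$ for the $\ell-1$ values of $i$ with $m\mid ni$, and is $n-1$
otherwise. Therefore
\begin{equation}\label{eq: sum}
\sum_{i=0}^{m-1}\Big\lfloor\frac{ni}{m}\Big\rfloor
=\frac{(m-1)(n-1)+\ell-1}{2}=k^+(m,n),
\end{equation}
and the case $\tau=n/m$ gives Theorem \ref{thm: singular}.

It remains to prove the equality cases in Theorem \ref{thm: type}. Suppose
that $\tau$ is an integer, and let $s=\lceil n/\tau\rceil\leq m$. Let the last
$s$ rows of $X$ form a block upper triangular matrix with fixed badly
approximable diagonal blocks. The first block has size
$1\times(n-(s-1)\tau)$ and the others have size $1\times\tau$. If instead
$1/\tau$ is an integer, do the same with the last $n/\tau\leq m$ rows and
$n$ diagonal blocks of size $(1/\tau)\times1$. In both cases Lemma
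\ref{lem: triangular} gives $X\in\DD_\tau(m,n)$ for every choice of the
remaining entries, and row $m-i$ has $\min(n,\lfloor\tau i\rfloor)$ of these
free entries. So $\DD_\tau(m,n)$ contains an affine subspace of the required
dimension.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
The upper bound follows from Theorem \ref{thm: type} and \eqref{eq: sum}.
By Lemma \ref{lem: lebesgue}, the lower bound follows from this claim:

\smallskip
\noindent$(*)$ \emph{For every $\rho>0$ there is a separating map
$f:[0,1]^{k^-(m,n)}\to M_{m,n}$ with $|f|\leq\rho$ whose image is uniformly
badly approximable.}
\smallskip

Let $k=\min(m',n')-1$, and let $f_0:[0,1]^k\to M_{m',n'}$ place the
coordinates of $\rho s/2$ in $k$ of the entries, the other entries being
zero. Theorem \ref{thm: cubes} with $\eta=\rho/5$ gives a separating map
$f_1:[0,1]^k\to M_{m',n'}$ with $|f_1|\leq\rho$ and uniformly badly
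approximable image. Consider block upper triangular matrices with $\ell$
diagonal blocks of size $m'\times n'$. Parametrize each diagonal block by its
own copy of $f_1$, and each entry above the diagonal blocks by its own copy
of $s\mapsto\rho s$. This defines a separating map on a cube of dimension
\[
\ell\big(\min(m',n')-1\big)+m'n'\,\frac{\ell(\ell-1)}{2}=k^-(m,n).
\]
Since $n'/m'=n/m$, its image is uniformly badly approximable by Lemma
\ref{lem: triangular}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: flow}]
Let $\Omega\subset\SL_d(\R)$ be the open set of matrices
$h=\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)$ whose diagonal
blocks $A\in M_{m,m}$ and $D\in M_{n,n}$ are invertible. By the Laplace
expansion of the determinant, every element of $\SL_d(\R)$ is moved into
$\Omega$ by a signed permutation of its columns. So $h\mapsto h\Z^d$ is a
local homeomorphism from $\Omega$ onto $\mathcal{L}_d$. The map
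\[
h\mapsto(X,X')=(A^{-1}B,\,D^{-1}C)\in M_{m,n}\times M_{n,m}
\]
is a submersion with fibers of dimension $m^2+n^2-1$.

We have $h=pu_X$ with $p$ block lower triangular, and $g_tpg_{-t}$ is bounded
for $t\geq0$, uniformly for $h$ in a compact subset of $\Omega$. Hence the
forward trajectory of $h\Z^d$ is bounded if and only if $X\in\Bad(m,n)$. By
symmetry, the backward trajectory is bounded if and only if
$X'\in\Bad(n,m)$. So the union of the bounded orbits is locally homeomorphic
to an open subset of $\R^{m^2+n^2-1}\times\Bad(m,n)\times\Bad(n,m)$, which
gives the upper bound.

For the lower bound, work in such a product chart around the identity. Take
the product of a small cube in the first factor with the maps given by $(*)$
for $(m,n)$ and $(n,m)$, with $\rho$ small. This is a separating map into
$\mathcal{L}_d$, and all orbits through its image lie in one compact set. The
closure of the union of these orbits is compact and invariant, and Lemma
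\ref{lem: lebesgue} bounds its dimension from below.
\end{proof}

\section{Proof of Theorem \ref{thm: staircase}}\label{sec: staircase}

We will treat the columns one at a time. Lemma \ref{lem: nobeling} supplies,
for each column separately, linear forms that can be given rational values.
To make the same forms work for all columns, we start with a long list of
forms and thin it out using Ramsey's theorem.

For $i\in\N$ let $v_i=(1,i,\dots,i^{m-1})\in\Z^m$. Any $m$ distinct vectors
$v_i$ are linearly independent. For finite $S\subset\N$ define
$\pi_S:\R^m\to\R^S$ by $\pi_S(x)=(v_i\cdot x)_{i\in S}$.

\begin{proposition}\label{prop: ramsey}
For every $n\geq0$ there is an integer $R_n\geq m$ with the following
property. Let $K\subset(\R^m)^n$ be nonempty and compact, and let
$I\subset\N$ have $R_n$ elements. Then there are an $m$-element subset
$I'\subset I$ and $e_1,\dots,e_n\in\{0,\dots,m\}$ such that:
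\begin{enumerate}[\upshape(i)]
\item $e_1+\dots+e_n\geq\dim K$;
\item for any subsets $S_1,\dots,S_n$ of $I'$ with $\#S_j=e_j$, there is
$(x_1,\dots,x_n)\in K$ such that $\pi_{S_j}(x_j)$ is rational for every $j$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm: staircase}]
By the sum theorem we may assume that $K$ is compact. Apply Proposition
\ref{prop: ramsey} with any $I$, write $I'=\{i_1,\dots,i_m\}$, and take
$p_a=v_{i_a}$ and $S_j=\{i_a:a\leq e_j\}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: ramsey}]
We use induction on $n$. For $n=0$ the set $K$ is a point, and we take
$R_0=m$. For $n\geq1$, choose $R_n\geq R_{n-1}$ by Ramsey's theorem so that,
for each $1\leq e\leq m$, every two-coloring of the $e$-element subsets of an
$R_n$-element set has a homogeneous subset with $R_{n-1}$ elements.

Let $B\subset(\R^m)^{n-1}$ be the projection of $K$ to the first $n-1$
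columns. For $y\in B$ put $K_y=\{x\in\R^m:(y,x)\in K\}$. By Proposition
\ref{prop: vainstein} there is $e\in\{0,\dots,m\}$ such that
$B_e=\{y\in B:\dim K_y\geq e\}$ is nonempty and
\begin{equation}\label{eq: fiber}
\dim K\leq\dim B_e+e.
\end{equation}
We claim that there are a nonempty compact $K'\subset B$ with
$\dim K'\geq\dim B_e$, and a set $H\subset I$ with $R_{n-1}$ elements, such
that
\begin{equation}\label{eq: rational}
\pi_S(K_y)\cap\Q^S\neq\varnothing
\quad\text{for all } y\in K' \text{ and all } S\subset H \text{ with } \#S=e.
\end{equation}

If $e=0$, take $K'=B$ and any $H$. Suppose that $e\geq1$ and let $y\in B_e$.
Color an $e$-element set $S\subset I$ according to whether $\pi_S(K_y)$ has
nonempty interior, and let $H$ be a homogeneous set with $R_{n-1}\geq m$
elements. By Lemma \ref{lem: nobeling} the interior is nonempty for at least
one $S\subset H$, hence for all of them. We can therefore choose, for every
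$e$-element set $S\subset H$, a closed ball $\beta_S\subset\R^S$ with
rational center and positive rational radius, such that $y$ belongs to
\[
C\big(H,(\beta_S)\big)=\{y'\in B:\beta_S\subset\pi_S(K_{y'})\text{ for all }S\}.
\]
This set is compact. Indeed it is the intersection, over $S$ and over
$z\in\beta_S$, of the projections to $B$ of the compact sets
$\{(y',x)\in K:\pi_S(x)=z\}$. There are countably many choices of $H$ and
$(\beta_S)$, and we have shown that the corresponding sets cover $B_e$. By
the sum theorem one of them has dimension at least $\dim B_e$. Taking it as
$K'$ proves the claim.

Apply the induction hypothesis to $K'$ and $H$. This gives $I'\subset H$ and
$e_1,\dots,e_{n-1}$, and we put $e_n=e$. Then (i) follows from
\eqref{eq: fiber}. Given $S_1,\dots,S_n$ as in (ii), the induction hypothesis
gives $y=(x_1,\dots,x_{n-1})\in K'$ with $\pi_{S_j}(x_j)$ rational for $j<n$.
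By \eqref{eq: rational} there is $x_n\in K_y$ with $\pi_{S_n}(x_n)$ rational.
\end{proof}

\section{Proof of Theorem \ref{thm: cubes}}\label{sec: cubes}

In this section $\gcd(m,n)=1$ and $c=\min(m,n)$. For $0<r<d$ we equip
$\bigwedge^r\R^d$ with its Euclidean norm $\|\cdot\|$. It is the orthogonal
sum of the spaces
\[
E_{r,k}=\textstyle\bigwedge^{r-k}\R^m\otimes\bigwedge^k\R^n,
\]
and $g_t$ acts on $E_{r,k}$ by the scalar $e^{\lambda t}$, where
$\lambda=(r-k)/m-k/n\in[-1,1]$. As $m,n$ are coprime and $0<r<d$, we have
$|\lambda|\geq1/mn$. Let $\pi_+$ be the orthogonal projection onto the sum of
the $E_{r,k}$ with $\lambda>0$. Then
\begin{equation}\label{eq: expand}
\|g_tw\|\geq e^{t/mn}\|\pi_+w\|\qquad(t\geq0).
\end{equation}
Fix $A\geq1$ bounding the operator norm of $u_Y$ on every exterior power, for
all $|Y|\leq1$. Each step of the construction will use the following
selection result.

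\begin{proposition}\label{prop: selection}
There is $\vre>0$, depending only on $m,n$, with the following property. Let
$P$ be a compact polyhedron with $\dim P<c$ and let $h:P\to\SL_d(\R)$ be
continuous. Let $(C_w)$ be a finite family of closed subsets of $P$, indexed
by nonzero decomposable vectors $w$ of degrees $1,\dots,d-1$, such that sets
indexed by distinct vectors of the same degree are disjoint. Then there is a
continuous $Y:P\to M_{m,n}$ with $|Y|\leq1$ such that
\[
\|\pi_+u_{Y(p)}h(p)w\|\geq\vre\|h(p)w\|\qquad\text{whenever } p\in C_w.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm: cubes}]
For a rational subspace $W\subset\R^d$ let $w_W$ be the exterior product of a
basis of $W\cap\Z^d$, with some fixed choice of sign. For $h\in\SL_d(\R)$
write $\|hW\|=\|hw_W\|$; this equals $1$ when $W=0$ or $W=\R^d$. We will use
the well-known inequality (see \cite[\S5]{EMM})
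\begin{equation}\label{eq: submodular}
\|h(W\cap W')\|\,\|h(W+W')\|\leq\|hW\|\,\|hW'\|.
\end{equation}

Choose $T$ with $\vre e^{T/mn}\geq1$ and $e^{-\kappa T}\leq1/2$, and put
$b=Ae^T$. Choose $t_0\geq0$ with $2e^{-\kappa t_0}\leq\eta$, and put
$t_j=t_0+jT$. We will define continuous maps $Y_j:P\to M_{m,n}$ with
$|Y_j|\leq1$, and set
\[
f_{j+1}=f_j+e^{-\kappa t_j}Y_j,\qquad h_j=g_{t_j}u_{f_j},
\]
so that $h_{j+1}=g_Tu_{Y_j}h_j$. Since $h_0(P)$ is compact, there is
$0<\delta<1/b$ with $\|h_0(p)W\|\geq\delta$ for all $p$ and $W$. Put
$\theta_r=\delta^{r(d-r)}$. We will maintain the inequalities
\begin{equation}\label{eq: invariant}
\|h_j(p)W\|\geq\theta_{\dim W}\qquad\text{for all } p\in P
\text{ and all rational } W,
\end{equation}
which hold for $j=0$.

Assume \eqref{eq: invariant} for some $j$. For $W$ of dimension $0<r<d$ let
\[
C_W=\{p\in P:\|h_j(p)W\|\leq b\,\theta_r\}.
\]
These sets are closed, and only finitely many are nonempty because $h_j(P)$
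is compact. Suppose that $p\in C_W\cap C_{W'}$, where $W\neq W'$ both have
dimension $r$. Then $W\cap W'$ and $W+W'$ have dimensions $r-i$ and $r+i$ for
some $i\geq1$. By \eqref{eq: submodular} and \eqref{eq: invariant},
\[
b^2\theta_r^2\geq\theta_{r-i}\theta_{r+i}=\delta^{-2i^2}\theta_r^2,
\]
contradicting $\delta<1/b$. So Proposition \ref{prop: selection} applies to
$h_j$ and the nonempty sets $C_W$, and we let $Y_j$ be the resulting map. If
$p\in C_W$, then \eqref{eq: expand} gives
\[
\|h_{j+1}(p)W\|\geq e^{T/mn}\vre\,\|h_j(p)W\|\geq\theta_r.
\]
If $p\notin C_W$, then $\|h_{j+1}(p)W\|\geq b^{-1}\|h_j(p)W\|\geq\theta_r$.
This proves \eqref{eq: invariant} for $j+1$.

The $f_j$ converge uniformly to a continuous map $f$, and
$|f-f_j|\leq2e^{-\kappa t_j}$. In particular $|f-f_0|\leq\eta$. Moreover
$g_{t_j}u_{f(p)}=u_Rh_j(p)$ for some $R$ with $|R|\leq2$. By
\eqref{eq: invariant} for lines $W$, the lattices $g_{t_j}u_{f(p)}\Z^d$ have
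no nonzero vector shorter than $A^{-2}\theta_1$. Every $t\geq0$ is within
$\max(t_0,T)$ of some $t_j$, so $f(P)$ is uniformly badly approximable.
\end{proof}

Proposition \ref{prop: selection} is proved by induction over skeleta, as in
Michael's selection theorem \cite{Michael}. Two lemmas supply the necessary
connectivity.

\begin{lemma}\label{lem: codim}
Let $w\in\bigwedge^r\R^d$ be nonzero and decomposable, where $0<r<d$. Then
the closed set $Z_w=\{Y\in M_{m,n}:\pi_+u_Yw=0\}$ is a finite union of
submanifolds of codimension at least $c$.
\end{lemma}

\begin{proof}
Let $W$ be the subspace represented by $w$. Put
$L_Y=u_Y^{-1}(0\oplus\R^n)$ and $k=\dim(W\cap L_Y)$. The subspace $u_YW$ has
a basis consisting of $k$ vectors in $0\oplus\R^n$ and $r-k$ vectors whose
projections to $\R^m$ are independent. So $u_Yw$ has a nonzero component in
$E_{r,k}$, and none in $E_{r,k'}$ for $k'<k$. Writing $j=r-k$, we see that
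$Y\in Z_w$ if and only if $j/m<k/n$. This forces $k\geq1$ and $j<m$.

The map $Y\mapsto L_Y$ is a chart of the Grassmannian of $n$-planes in
$\R^d$. The $n$-planes meeting $W$ in dimension exactly $k$ form a
submanifold of codimension $k(m-j)$. If $k=n$ this is at least $n$. If
$1\leq k<n$, then
\[
k(m-j)>\frac{m\,k(n-k)}{n}\geq\frac{m(n-1)}{n}\geq c-1 .\qedhere
\]
\end{proof}

Let $\mathcal F$ be the space of all sets $F$ of unit decomposable vectors
containing at most one vector of each degree $1,\dots,d-1$. It is a finite
disjoint union of compact spaces. For $F\in\mathcal F$ and $\alpha>0$ define
the compact set
\[
S(F,\alpha)=\{Y:|Y|\leq1-\alpha,\ \|\pi_+u_Yw\|\geq\alpha
\text{ for all }w\in F\}.
\]
It grows as $\alpha$ decreases. Also
\begin{equation}\label{eq: perturb}
S(F,\alpha)\subset S(F',\alpha/2)
\end{equation}
if every vector of $F'$ is within $\alpha/2A$ of a vector of $F$.

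\begin{lemma}\label{lem: uniform}
For every $\alpha>0$ there is $\alpha'\in(0,\alpha]$ such that, for all
$F\in\mathcal F$, the set $S(F,\alpha')$ is nonempty, and every continuous
map from a sphere of dimension at most $c-2$ to $S(F,\alpha)$ is
null-homotopic in $S(F,\alpha')$.
\end{lemma}

\begin{proof}
Fix $F_0\in\mathcal F$ and let
$O=\{Y:|Y|<1\}\sm\bigcup_{w\in F_0}Z_w$. This set is open, and each of its
compact subsets lies in $S(F_0,\beta)$ for some $\beta>0$. By Lemma
\ref{lem: codim} and transversality, $O$ is nonempty and $(c-2)$-connected.

Choose a nonempty compact polyhedron $Q$ with
$S(F_0,\alpha/2)\subset Q\subset O$. The inclusion of the $(c-2)$-skeleton of
$Q$ in $O$ is null-homotopic. Choose $\beta$ so that $S(F_0,\beta)$ contains
both $Q$ and the image of a null-homotopy. By cellular approximation, every
map from a sphere of dimension at most $c-2$ to $Q$ is null-homotopic in
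$S(F_0,\beta)$. For all $F$ near $F_0$, \eqref{eq: perturb} gives
\[
S(F,\alpha)\subset S(F_0,\alpha/2)\subset Q,\qquad
S(F_0,\beta)\subset S(F,\beta/2).
\]
So $\alpha'=\min(\alpha,\beta/2)$ works on a neighborhood of $F_0$, and the
lemma follows from the compactness of $\mathcal F$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: selection}]
By Lemma \ref{lem: uniform} there is $\vre_0>0$ with
$S(F,\vre_0)\neq\varnothing$ for all $F$. In the notation of that lemma, put
$\vre_i=(\vre_{i-1}/2)'$ for $1\leq i\leq c-1$, and let $\vre=\vre_{c-1}/2$.
These numbers depend only on $m,n$.

Triangulate $P$ so finely that the following two conditions hold.
\begin{enumerate}[(a)]
\item For each simplex $\sigma$, the union of the simplices containing
$\sigma$ meets at most one set $C_w$ in each degree.
\item If $p,p'$ lie in a common simplex and $w\neq0$, then the unit vectors
in the directions of $h(p)w$ and $h(p')w$ are within $\vre/A$ of each other.
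\end{enumerate}
Condition (b) can be met for all $w$ at once, since it holds when
$h(p)h(p')^{-1}$ is close enough to the identity.

For each simplex $\sigma$ pick $p_\sigma\in\sigma$. Let $D(\sigma)$ be the
set of those $w$ for which $C_w$ meets a simplex containing $\sigma$, and put
\[
F_\sigma=\big\{h(p_\sigma)w/\|h(p_\sigma)w\|:w\in D(\sigma)\big\}.
\]
By (a), $F_\sigma\in\mathcal F$. We define $Y$ on successive skeleta so that
$Y(\sigma)\subset S(F_\sigma,\vre_i)$ for every $i$-simplex $\sigma$. On
vertices this is possible by the choice of $\vre_0$. Let $\sigma$ be an
$i$-simplex with $1\leq i\leq c-1$. For a proper face $\sigma'$ of $\sigma$
we have $D(\sigma)\subset D(\sigma')$, so (b) and \eqref{eq: perturb} give
\[
Y(\sigma')\subset S(F_{\sigma'},\vre_{i-1})\subset S(F_\sigma,\vre_{i-1}/2).
\]
Thus $Y$ maps the $(i-1)$-sphere $\partial\sigma$ into
$S(F_\sigma,\vre_{i-1}/2)$. By Lemma \ref{lem: uniform} it extends to a map
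$\sigma\to S(F_\sigma,\vre_i)$.

Finally, let $p\in C_w$ and let $\sigma$ be a simplex containing $p$. Then
$w\in D(\sigma)$ and $Y(p)\in S(F_\sigma,2\vre)$. Together with (b), this
gives $\|\pi_+u_{Y(p)}h(p)w\|\geq\vre\|h(p)w\|$.
\end{proof}

\end{document}
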